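# The ODE/IM correspondence for the local integrals of motion of quantum KdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bazhanov, Lukyanov and Zamolodchikov (BLZ) conjectured that the level $N$ eigenstates of quantum KdV correspond to "monster potentials" with $N$ roots, the eigenvalues of the local integrals of motion being WKB coefficients. We prove this for all levels and all spins. Every monster potential gives a joint eigenvalue, and for generic parameters this is a bijection onto the spectrum. In particular, we prove the weak BLZ conjecture of Conti and Masoero.

## 1. The problem and the result

Let $\alpha>0$ and $p\in\mathbb C$, and put
$$M=2\alpha+2,\qquad L=Mp^2-\tfrac14,\qquad c=1-\frac{6\alpha^2}{1+\alpha},\qquad \Delta=\frac{p^2}2+\frac{c-1}{24}.$$
Write $\operatorname{par}(N)$ for the number of partitions of $N$.

**Monster potentials.** A monster potential of level $N$ is
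$$V(x)=x^{2\alpha}+\frac L{x^2}-2\,\partial_x^2\sum_{i=1}^N\log(x^M-z_i),$$
where the $z_i$ are distinct and nonzero, and $\psi''=(V-E)\psi$ has trivial monodromy at the points $x^M=z_i$ for all $E$. Equivalently, the Laurent series of $V$ at these points has no linear term. This is the BLZ system [1]:
$$\sum_{l\ne i}\frac{z_i\big(z_i^2+(3+\alpha)(1+2\alpha)z_iz_l+\alpha(1+2\alpha)z_l^2\big)}{(z_i-z_l)^3}-\frac{\alpha z_i}{4(1+\alpha)}+\Delta=0 .$$

**WKB coefficients.** Let $R_m[V]=V^m+\cdots$ be the Gelfand–Dickey polynomials. With $\mathcal B=-\frac14\partial^3+V\partial+\frac12V'$, they satisfy $R_0=1$ and
$$\mathcal BR_m=\frac{2m+1}{2m+2}R_{m+1}',\qquad \delta R_m\equiv mR_{m-1}\,\delta V \pmod{\text{total derivatives}}.\tag{1}$$
Since $\partial R_m/\partial V=mR_{m-1}$, we have
$$R_m=\sum_{n\ge0}m^{\underline n}\,C_n[V]\,V^{m-n},\qquad m^{\underline n}=m(m-1)\cdots(m-n+1).\tag{2}$$
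Here $C_n$ is a polynomial in $V',V'',\dots$, in which a monomial with $d$ factors contains $2(n-d)$ derivatives. Formula (2) defines $R_m$ for complex $m$, as a series graded by the number of derivatives. The identities (1) persist by polynomiality in $m$.

For odd $s\geq -1$ put $n=\frac{s+1}2$ and $m=\frac12+\frac{s(1+\alpha)}{2\alpha}$. At infinity, $xR_m[V]$ is a Laurent series in $x^{-M}$. Define
$$W_s=\frac{[x^{-1}]\,R_m[V]}{\binom mn M^n}=p^{s+1}+\cdots .$$
This is a polynomial in $p$ and the $z_i$, with coefficients rational in $\alpha$ and regular for $\alpha>0$. For example,
$$W_1=p^2+2N-\tfrac1{12},\qquad W_3=(p^2+2N)^2-\tfrac12(p^2+2N)+\tfrac{2c+25}{720}+\tfrac{4\alpha}{1+\alpha}\textstyle\sum z_i .\tag{3}$$

These are the usual WKB coefficients. Indeed, expand the diagonal heat kernel $(4\pi\tau)^{-1/2}\sum(-\tau)^kR_k/k!$ about $e^{-\tau x^{2\alpha}}$ and integrate termwise. For irrational $\alpha$, the coefficient of $\tau^{m-1/2}$ is $\Gamma(-m)[x^{-1}]R_m/(4\alpha\sqrt\pi)$. A Laplace transform gives the WKB series of the logarithmic derivative of the spectral determinant.

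**Quantum KdV.** Feigin and Frenkel [6] proved that, for generic $c$, there are Virasoro densities
$$T_{s+1}=(2T)^{(s+1)/2}+(\text{terms with derivatives}),\qquad s=1,3,5,\dots,$$
of weight $s+1$, whose zero modes $I_s$ on the cylinder commute. We let them act on the Fock module $\mathcal F_p$, which for generic parameters is the Verma module of highest weight $\Delta$. Section 2 shows that this action is defined for every $c$.

**Theorem.** *Let $N\ge0$.*

**(a)** *For all $\alpha>0$ and $p\in\mathbb C$, there are at most $\operatorname{par}(N)$ monster potentials of level $N$.*

**(b)** *For each of them there is a nonzero vector $v\in\mathcal F_p$ of level $N$ with $I_sv=W_sv$ for all odd $s\geq1$.*

**(c)** *For $(\alpha,p)$ outside a proper algebraic subset depending on $N$, there are exactly $\operatorname{par}(N)$ monster potentials. The joint spectrum of the $I_s$ on level $N$ is then simple, and (b) is a bijection onto it.*

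**Previous results.**

- BLZ [1] stated the conjecture and checked the first three integrals at levels $1,2,3$. Further explicit computations are in [9].
- Part (a) and the count in (c) form the weak BLZ conjecture of Conti and Masoero [4]. They found the large $p$ asymptotics of the roots and reduced the conjecture to a perturbation problem, which they left open for $N\ge10$. Their completeness result at large momentum [5] is conditional on that problem.
- Felder and Veselov [7] identified the limiting configurations with fixed points in the Calogero–Moser space.
- At the free-fermion point $\alpha=1$, $c=-2$, Masoero and Ruzza [10] proved completeness and matched the first three integrals. Zhou [13] completed the classification there and treated all spins.

To my knowledge, none of (a)–(c) was known for arbitrary $N$ at general central charge. The theorem concerns the local integrals. I do not prove the further BLZ assertion that the full spectral determinants are eigenvalues of the $Q$-operators.

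**Method.** The starting point is the idea used in [8]: rational extensions of the oscillator are labelled by Maya diagrams, and a Darboux transformation flips one site. We turn it into a trace formula (Lemma 9), which matches the two sides at $p=\infty$. We then show that both sides solve one formal equation, which determines all orders in $1/p$.

That equation is an algebraic counterpart of the Wiener–Hopf analysis in [2, 3]. On the quantum side we derive it from the factorization argument of Zamolodchikov and Smirnov–Zamolodchikov [11].

## 2. Free fermions and a uniqueness lemma

Let $\mathcal V=\mathbb C[j,j',\dots]$ be the Heisenberg vertex algebra, with $j$ of weight 1. It contains $T=\frac12j^2+\gamma j'$, where $c=1-12\gamma^2$. On $\mathcal F_a$ we use cylinder fields $v(x)$ [14], with $j(x)=a+\sum_{n\ne0}a_ne^{-nx}$. The zero mode $o(v)$ satisfies
$$o(\partial v)=0,\qquad [o(u),v(x)]=(u_{(0)}v)(x).$$
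Let $\mathfrak g=\mathcal V/\partial\mathcal V$, with bracket $u_{(0)}v$. The *symbol* of an element is obtained by setting $j'=j''=\dots=0$.

Identify $\mathcal V$ with the charge zero part of the fermions $\psi(x)\psi^*(0)\sim1/x$. Then $\mathcal F_a$ has a basis $|\lambda\rangle$ indexed by partitions, where $|\lambda\rangle$ is the Maya diagram with particles at $a+\lambda_i-i+\frac12$.

The element $\rho_m=(\partial^m\psi)_{(-1)}\psi^*$ has weight $m+1$ and symbol $j^{m+1}/(m+1)$. Its zero mode acts on $|\lambda\rangle$ by $q_m$, where
$$\sum_{i\ge1}e^{t(a+\lambda_i-i+1/2)}=\frac1t+\sum_{m\ge0}q_m\frac{t^m}{m!}.$$
Write $q_\lambda(t)$ for this series at $a=0$. As functions of $(a,\lambda)$ the $q_m$ are algebraically independent, and $\partial_aq_m=mq_{m-1}+\delta_{m0}$. Give $q_m$ weight $m+1$, and put
$$q[x_1^{m_1}\cdots x_r^{m_r}]=q_{m_1}\cdots q_{m_r},\qquad \delta_x=\sum_m x^m\frac{\partial}{\partial q_m},\qquad \langle v\rangle_0=\langle\lambda|o(v)|\lambda\rangle .$$

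**Lemma 1.**

1. *The centralizer of $\rho_2$ in $\mathfrak g$ is spanned by $1$ and the $\rho_m$.*
2. *If $v$ has weight $d$, then $\langle v\rangle_0$ is a polynomial of weight $d$ in the $q_m$, and $\delta_x^2\langle v\rangle_0=0$.*
3. *If $\langle v\rangle_0$ vanishes identically, then $v\in\sum_m(\rho_m)_{(0)}\mathcal V$.*

*Proof.* Write $\mathcal V=\bigoplus\mathcal V^r$, where $\mathcal V^r$ is spanned by normally ordered products of $r$ fields $\partial^{k_i}\psi$ and $r$ fields $(-\partial)^{l_i}\psi^*$. Encode such a product by $f(x,y)=\det(x_b^{k_i})\det(y_b^{l_i})$. Then $(\rho_m)_{(0)}$ acts as multiplication by $P_m=\sum x_b^m-\sum y_b^m$, and $\partial=P_1$.

The space $\mathcal V^r$ is free of rank one over the polynomial ring generated by $P_1,\dots,P_r$ and the first $r$ power sums of $x$. For $r\ge2$, $P_2$ is not a zero divisor modulo $P_1$. This gives 1.

By Wick's theorem, the product has expectation $\pm\det(q_{k_i+l_b})=\pm q[f(x,x)]/r!$. Antisymmetry gives 2. If $f(x,x)=0$, then $f\in(P_1,\dots,P_r)\mathcal V^r$, which gives 3. ∎

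Direct calculation gives, in $\mathfrak g$,
$$T_2=j^2,\qquad T_4=j^4-\tfrac{c+5}3j'^2=4\rho_3-\tfrac{c+2}3j'^2.\tag{4}$$
Let $\hbar$ have weight $-1$, and let $\sigma$ be the automorphism $j\mapsto\hbar^{-1}+j$. Modulo the central elements $1,j,j^2$, we have $\hbar\,\sigma T_4=12\rho_2+O(\hbar)$. Lemma 1 therefore implies:

(†) *If $0\neq v\in\mathfrak g((\hbar))$ is homogeneous and commutes with $\sigma T_4$, its lowest $\hbar$-coefficient is a multiple of $1$ or of some $\rho_m$. In particular, that coefficient has nonzero symbol.*

So $T_{s+1}$ is the only element of weight $s+1$ and symbol $j^{s+1}$ commuting with $T_4$. It is thus rational in $c$. It has no pole, because the leading coefficient at a pole would have zero symbol. At $c=-2$, uniqueness gives $T_{s+1}=(s+1)\rho_s$.

**Definition.** Let $\mathcal E=\hbar\partial_\hbar+t\partial_t$ and $G\in1+\frac\hbar t\mathbb C[[\frac\hbar t]]$. A *$G$-solution of type $\lambda$* is a series
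$$\Phi\in\frac1{t+\hbar}+t\,\mathbb C[[t,\hbar]]\ \subset\ \mathbb C((t))[[\hbar]]$$
such that $\Phi\equiv q_\lambda \bmod\hbar$ and $F=G\Phi$ satisfies
$$\mathcal EF=t\,\phi F\quad\text{for some }\phi\in\mathbb C[\partial_t][[\hbar]].\tag{5}$$

**Lemma 2.**

1. *There is at most one $G$-solution of each type.*
2. *Let $\Phi$ and $\tilde\Phi$ be a $G$-solution and a $\tilde G$-solution of type $\emptyset$. If they agree at $t=\hbar$ and at $t=3\hbar$, then $G=\tilde G$.*

*Proof.* Suppose that two pairs $(G,\Phi)$ of type $\lambda$ agree modulo $\hbar^n$, with $n\geq1$. Let their differences at order $\hbar^n$ be $gt^{-n}$ and $\epsilon(t)$. The derivatives of $q=q_\lambda$ are linearly independent. So the two operators $\phi$ equal $\partial_t$ modulo $\hbar$ and agree modulo $\hbar^n$. The coefficient of $\hbar^n$ in (5) now gives
$$\epsilon/t+g\,t^{-n-1}q\in\mathbb C[\partial_t]\,q .$$
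If $g=0$, the left side is regular at $t=0$, so it vanishes. This proves 1 by induction.

In 2, $\Phi-\tilde\Phi$ is divisible by $t(t-\hbar)(t-3\hbar)$, so $\epsilon=O(t^3)$. Also $q=1/(2\sinh\frac t2)$ is odd. Each product $q^{(i)}q^{(l)}$ is even or is a derivative, so it has no residue. Multiplying the relation by $q$ and by $q'$ and taking residues gives
$$g\,[t^n]q^2=g\,[t^{n+1}]q^2=0 .$$
Every even coefficient of $q^2=-\partial_t(e^t-1)^{-1}$ is nonzero, because the even Bernoulli numbers are. Hence $g=0$ and $\epsilon=0$, and induction applies. ∎

## 3. The quantum side

### Densities and currents

Let $\mathfrak a\subset\mathfrak g[[\hbar]]$ be the closed $\mathbb C$-span of $1$, $\hbar j$ and the $\hbar^{s+1}\sigma T_{s+1}$. It is commutative. By (†), the symbol map $\mathfrak a\to\mathbb C[[\hbar j]]$ preserves the order in $\hbar$. Its image is dense, so it is an isomorphism.

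We can therefore choose $r_m=\rho_m+O(\hbar)\in\mathcal V[[\hbar]]$ of weight $m+1$, with $r_0=j$ and $\hbar^{m+1}r_m\in\mathfrak a$, such that $r(t)=\sum r_mt^m/m!$ has symbol
$$\frac{(1+\hbar j)^{1+t/\hbar}-1}{t+\hbar}.$$

Let $\mathsf L$ be the weight operator of $\mathcal V$, and put $\mathsf K=\partial/\partial j+\hbar(\mathsf L-1)$. Then $\mathsf K$ is a derivation of the $(0)$-product, and
$$\mathsf K\partial=\partial(\mathsf K+\hbar),\qquad (\mathsf K+\hbar)\sigma=\hbar\sigma\mathsf L .$$
Thus $\hbar^{-1}\mathsf K$ preserves $\mathfrak a$. Comparing symbols gives, modulo total derivatives,
$$r(s\hbar)\equiv\frac{\hbar^{s+1}\sigma T_{s+1}-1}{(s+1)\hbar},\qquad \mathsf Kr_n\equiv nr_{n-1}+\delta_{n0}.\tag{6}$$

On $\mathcal F_a$, the operator $o(\sigma T_{s+1})$ is $I_s$ at $p=\hbar^{-1}+a$. For $a=0$, the commuting operators $o(r_m)$ have simple joint spectrum modulo $\hbar$. So the projector onto $|\lambda\rangle$ lifts to a joint eigenprojector $\Pi_\lambda(\hbar)$. For general $a$, the eigenprojector is $\Pi_\lambda(1/p)$.

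Let $I_s^\lambda$ be the corresponding eigenvalue of $I_s$, and put
$$\langle v\rangle=\operatorname{tr}\big(\Pi_\lambda(1/p)\,o(v)\big),\qquad \Phi(t)=\frac1{t+\hbar}+\langle r(t)\rangle .$$
We regard $\langle v\rangle$ as an element of $\mathcal R[[\hbar]]$, where $\mathcal R$ is the ring of $\mathbb C[a]$-valued functions of $\lambda$. By (6),
$$\Phi(s\hbar)=\hbar^sI_s^\lambda/(s+1).\tag{7}$$

**Proposition 3.** *There is a series $G$, depending only on $c$, such that $\Phi|_{a=0}$ is a $G$-solution of type $\lambda$ for every $\lambda$.*

The proof occupies the rest of this section. The derivations $D_n=(r_n)_{(0)}$ commute, and $\langle D_nv\rangle=0$. For $n\geq1$, define the *current* $\Omega_{mn}$ of weight $m+n$ by $D_nr_m=\partial\Omega_{mn}$. Set $\Omega_{m0}=0$. Since $\partial$ is injective in positive weight,
$$D_l\Omega_{mn}=D_n\Omega_{ml}.\tag{8}$$
Put
$$\omega_{ml}=\frac{\langle\Omega_{m,l+1}\rangle}{l+1},\qquad f_m=\partial_t^m\frac1t+\sum_{l\ge0}\omega_{ml}\frac{t^l}{l!}.$$
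Modulo $\hbar$, the current $\Omega_{mn}$ is encoded by $x^m(x^n-y^n)/(x-y)$. Hence $\omega_{ml}\equiv q_{m+l}$.

**Lemma 4.** *We have $\partial_a\Phi=tf_0$ and $\Phi=\sum_m\hbar^mf_m/m!$. Moreover,*
$$\big(\partial_a+\hbar^2\partial_\hbar+\hbar(m+l+1)\big)\omega_{ml}=m\,\omega_{m-1,l}+l\,\omega_{m,l-1}+\delta_{m+l,0}.\tag{9}$$

*Proof.* Skew symmetry says that $v_{(0)}u=-u_{(0)}v+\partial(u_{(1)}v)+\partial^2(\cdots)$.

For $u=j$ it gives $\langle\Omega_{0n}\rangle=\langle\partial r_n/\partial j\rangle$ for $n\ge1$. This equals $\partial_a\langle r_n\rangle$ by first-order perturbation theory, which proves the first identity.

Next take $u=j+\hbar j^2/2\equiv r(\hbar)$. Changing $u$ by $\partial w$ changes its current by $D_nw$, which has zero expectation. So, by (6),
$$\sum_m\frac{\hbar^m}{m!}\langle\Omega_{mn}\rangle=\langle\mathsf Kr_n\rangle=n\langle r_{n-1}\rangle\qquad(n\geq1).$$
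This is the second identity.

Applying $\mathsf K$ to $D_nr_m=\partial\Omega_{mn}$ gives
$$\langle(\mathsf K+\hbar)\Omega_{mn}\rangle=n\langle\Omega_{m,n-1}\rangle+m\langle\Omega_{m-1,n}\rangle+\text{const}.$$
By weight, the constant vanishes unless $(m,n)=(0,1)$, when it equals $\partial_aq_0=1$. Finally, $\partial_a+\hbar^2\partial_\hbar$ kills $p$. For $v$ of weight $d$, it therefore sends $\langle v\rangle$ to $\langle(\mathsf K+\hbar-\hbar d)v\rangle$. This gives (9). ∎

### Factorization

Call a matrix $(\omega_{ml})_{m,l\ge0}$ over $\mathcal R[[\hbar]]$ *admissible* if $\omega_{ml}\equiv q_{m+l}\bmod\hbar$, equation (9) holds, and the following condition holds.

(A) *Give $\omega_{ml}$ weight $m+l+1$. Suppose that a $\mathbb C[\hbar]$-linear combination of minors of $\omega$, including the empty minor $1$, is homogeneous of weight $d$ and equals $\hbar^nB+O(\hbar^{n+1})$. Then $B$ is a polynomial of weight $d+n$ in the $q_m$, and $\delta_x^2B=0$.*

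**Lemma 5.** *The matrix $\omega$ defined above is admissible.*

*Proof.* We first show that every minor equals $\langle v\rangle$ for some $v\in\mathcal V[[\hbar]]$ of the same weight. Consider forms in symbols $d\tau_1,d\tau_2,\dots$ with coefficients in $\mathcal V[[\hbar]]$ and differential $\sum d\tau_n\wedge D_n$. By (8), each $\Omega_m=\sum_n\Omega_{mn}d\tau_n$ is closed.

Let $A$ and $A'$ be closed forms of positive degree. Their wedge product, formed with the $(-1)$-product, is closed because the $D_n$ are derivations. Consider two deformed eigenstates $\mu\ne\lambda$, and let $\theta\ne0$ be the one-form whose coefficients are the differences of their $o(r_n)$-eigenvalues.

By closedness, the matrix elements of $A$ and $A'$ between these states are killed by $\theta\wedge$. They are therefore divisible by $\theta$ over the fraction field of $\mathbb C[a][[\hbar]]$, and their wedge product vanishes. Inserting a complete set of eigenstates gives
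$$\langle A(x)\wedge A'(0)\rangle=\langle A\rangle\wedge\langle A'\rangle .$$
The constant term of the operator product expansion gives $\langle A\wedge A'\rangle=\langle A\rangle\wedge\langle A'\rangle$. Iterating with the forms $\Omega_m$ produces all minors.

Now let $v$ have weight $d$, with $\langle v\rangle=\hbar^nB+O(\hbar^{n+1})$. If $n=0$, apply Lemma 1(2). If $n>0$, Lemma 1(3) gives homogeneous $u_m$ such that $v-\sum D_mu_m$ is divisible by $\hbar$. Divide by $\hbar$ and use induction on $n$. ∎

### Rigidity

To a matrix $\omega$ attach the closed $\mathcal R[[\hbar]]$-span $\mathcal U$ of the series $f_m$. It is the graph of a map from polar parts in $t$ to regular parts. Put
$$\nabla=\partial_a+\hbar\mathcal E-t .$$
Equation (9) reads $\nabla f_m=mf_{m-1}-\hbar(m+1)f_m$. It is equivalent to $\nabla\mathcal U\subset\mathcal U$, since an element of $\mathcal U$ is determined by its polar part.

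Multiplication of $\mathcal U$ by any $G\in1+\frac\hbar t\mathbb C[[\frac\hbar t]]$ preserves admissibility. Indeed, $G$ commutes with $\nabla$ and has weight zero when $t$ has weight $-1$. In block form, the new matrix is
$$G_+\,\omega\,(1+C\omega)^{-1}G_-^{-1}.$$
Modulo any power of $\hbar$, the matrices $G_+$ and $G_-^{-1}$ are band matrices, and $C=O(\hbar)$ has finitely many nonzero entries. By Cauchy–Binet, each new minor is a homogeneous combination of old minors divided by $\det(1+C\omega)=1+O(\hbar)$. So (A) is preserved.

**Lemma 6.** *If $\omega$ is admissible, then $G\mathcal U$ is invariant under $\partial_t$ for some $G$.*

*Proof.* Invariance means that $\omega_{m,l+1}=\omega_{m+1,l}$. Suppose that
$$\omega_{m,l+1}-\omega_{m+1,l}=\hbar^n\beta_{ml}+O(\hbar^{n+1}),\qquad n\ge1.$$
It suffices to remove $\beta$ by a factor $1+g(\hbar/t)^n$, since the product of these factors converges. By (A) and (9), $\beta_{ml}$ is a polynomial of weight $m+l+n+2$, and
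$$\delta_x^2\beta_{ml}=0,\qquad \partial_a\beta_{ml}=m\beta_{m-1,l}+l\beta_{m,l-1}.\tag{10}$$

*Step 1: $\beta$ has degree at most two in the $q_m$.* View $\omega$ and $\beta$ as bilinear forms on $\mathbb C[u]$, and write $[f_1,f_2|h_1,h_2]=\det\omega(f_i,h_k)$. The combination
$$[f,1|uh,1]+[f,1|h,u]-[uf,1|h,1]-[f,u|h,1]$$
equals $\hbar^nB+O(\hbar^{n+1})$, where
$$B=\beta(f,h)\,q_0+q[fh]\,\beta(1,1)-\beta(f,1)\,q[h]-q[f]\,\beta(1,h).$$
By (A) and linearity, $\delta_x^2B=0$. Therefore
$$\delta_x\beta(f,h)=0\quad\text{whenever } f(x)=h(x)=0 .$$
So $\delta_x\beta$, as a functional on $\mathbb C[u_1,u_2]$, kills the ideal generated by $(u_1-x)(u_2-x)$. Three such ideals with distinct $x$ sum to the unit ideal. Hence $\delta_x\delta_y\delta_z\beta=0$.

*Step 2: the quadratic part.* Two such ideals sum to the ideal of the two points $(x,y)$ and $(y,x)$. Hence
$$\delta_x\delta_y\beta_{ml}=A(x,y)\,x^my^l+A(y,x)\,y^mx^l$$
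for a rational function $A$. By weight, $A$ is homogeneous of degree $n$. Since $[\delta_x,\partial_a]=d\delta_x/dx$, equation (10) gives $(\partial_x+\partial_y)A=0$. Thus $A$ is a constant multiple of $(x-y)^n$.

Multiply $\mathcal U$ by $1+g(\hbar/t)^n$ and restore the polar parts of the $f_m$. Up to terms of degree at most one, the coefficient of $\hbar^n$ in $\omega_{ml}$ changes by
$$-\frac g{(n-1)!}\,q[x^my^l(x-y)^{n-1}].$$
So $A$ changes by $g(x-y)^n/(n-1)!$. Choose $g$ to make $A=0$.

*Step 3: the linear part.* Now $\beta_{ml}$ is a multiple of $q_{m+l+n+1}$. A nonzero entry with $m+l$ minimal would be killed by $\partial_a$, by (10). This is impossible, so $\beta=0$. ∎

*Proof of Proposition 3.* Lemma 4 gives $\nabla\Phi=0$. Hence $\hbar\mathcal E\Phi=t(\Phi-f_0)$, and so $\mathcal E\Phi\in t\,\mathcal U$.

Take $G$ from Lemma 6, fix $\lambda$, and set $a=0$. The derivatives of $F=G\Phi$ lie in $G\mathcal U$ and reduce to the $f_m$ modulo $\hbar$. Therefore $G\mathcal U=\mathbb C[\partial_t][[\hbar]]F$. Since $\mathcal EG=0$, equation (5) follows. Finally, $\langle r(0)\rangle=a=0$, so $\Phi$ has the required form. ∎

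## 4. Monster potentials at large momentum

Fix $\alpha>0$ and put
$$\hbar=\frac1p,\qquad \kappa=\frac{2\alpha}{1+\alpha},\qquad \eta^2=\frac\hbar{2M},\qquad \varepsilon^2=\kappa\hbar\eta^2,\qquad x_0^M=\frac{Mp^2}\alpha .$$
Use the variables $\xi=x/x_0=1+\eta y$ and $\zeta=\xi^M$, and write $\zeta_i=z_i/x_0^M$. Define $u(y)$ by
$$\varepsilon^2x_0^2V=V_0-\varepsilon^2\Big(\frac1{4\xi^2}+2\partial_\xi^2\sum_i\log(\zeta-\zeta_i)\Big)=1+\kappa\hbar\,u,\qquad V_0=\frac{\zeta+\alpha}{(1+\alpha)\xi^2}.\tag{11}$$
When all $\zeta_i=(1+\eta y_i)^M$ are near 1, we have
$$u=U(y)+\sum_i\frac2{(y-y_i)^2},\qquad U=\frac{V_0-1}{\kappa\hbar}+\eta^2H(\eta y;\eta y_1,\dots,\eta y_N).$$
Here $H$ is holomorphic near 0 and symmetric in its last $N$ arguments, and $U|_{\eta=0}=y^2/4$. The BLZ system becomes
$$U'(y_i)=\sum_{l\ne i}\frac4{(y_i-y_l)^3}.\tag{12}$$

The Calogero–Moser space is
$$\mathcal C_N=\{(X,Y):\operatorname{rank}([X,Y]+1)=1\}/GL_N .$$
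We use the following facts.

- It is a smooth affine symplectic variety. Where $X$ has distinct eigenvalues $y_i$, one may take $X$ diagonal and $Y_{il}=(y_i-y_l)^{-1}$ for $i\ne l$. The $y_i$ and $Y_{ii}$ are then local coordinates [12].
- The function $\operatorname{tr}(Y^2-X^2/4)$ generates the $\mathbb C^*$-action that scales $Y\pm X/2$ with opposite weights. Its fixed points are indexed by the partitions of $N$ [12]. Being isolated fixed points, they are nondegenerate critical points.
- At the fixed point $\lambda=(\lambda_1,\dots,\lambda_r)$, the polynomial $\det(y-X)$ is proportional to the Wronskian $P_\lambda$ of the Hermite polynomials $He_{\lambda_i+r-i}(y)$ [7].

Equations (12), together with $Y_{ii}=0$, say that the one-form
$$\vartheta=d\operatorname{tr}Y^2-\operatorname{tr}(U'(X)\,dX)$$
vanishes. For small $\eta$, this form is holomorphic near any given compact subset of $\mathcal C_N$. By the implicit function theorem, each fixed point $\lambda$ continues to a unique zero of $\vartheta$, holomorphic in $\eta$ and locally in $\alpha$. Call it the *branch* $\lambda$.

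The symmetry $(X,Y,\eta)\mapsto(-X,-Y,-\eta)$ preserves each branch. So symmetric polynomials in the $\zeta_i$ are holomorphic in $\hbar$. Call a branch *simple* if its $y_i$ are distinct for small $\eta\ne0$. The branch $(N)$ is simple, since $He_N$ has simple zeros.

**Proposition 7.** *For each $p$ there are finitely many monster potentials of level $N$. For large $|p|$, they are exactly those given by the simple branches.*

*Proof.* The first two estimates are essentially in [4]. Take a sequence of solutions, passing to subsequences as needed.

*Bounds on $z_i$.* Let $C$ be the set of $i$ with $z_i/z_1\to1$, and choose poles $x_i$ with $x_i/x_1\to1$. For $i\in C$, the equation at $x_i$ reads
$$2\alpha z_i-2L-4x_i^3\sum_{l\in C\setminus\{i\}}(x_i-x_l)^{-3}=O(1).$$
Multiply by $(x_1/x_i)^3$ and sum over $C$. The singular terms cancel, leaving
$$\alpha z_1(1+o(1))=L(1+o(1))+O(1).$$
The same holds for every root. For fixed $p$, the solutions thus form a bounded locally closed algebraic set, which is finite. For $p\to\infty$, all $\zeta_i\to1$.

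*Bounds on $y_i$.* Now $U'(y_i)=\frac12y_i(1+o(1))+o(1)$. Summing (12) over the $y_i$ at bounded distance from $y_1$ shows that $y_1$ is bounded. The same holds for every $y_i$.

*Compactness in $\mathcal C_N$.* Two matrices whose commutator has rank at most one are simultaneously triangularizable [15]. If both are nilpotent, all traces of nonempty words in them vanish. By the graded Nakayama lemma, traces of words on the variety $\operatorname{rank}([X,Y]+\tau)\le1$ are therefore integral over $\mathbb C[\tau,\operatorname{tr}X^i,\operatorname{tr}Y^i]$. So it suffices to bound the spectral radius $\varrho$ of $Y$.

At a zero of $\vartheta$, the vector field $\dot X=2Y$, $\dot Y=U'(X)$ vanishes on $\mathcal C_N$. Applying it to $\operatorname{tr}XY^k$ gives
$$2\operatorname{tr}Y^{k+1}=-\sum_{i=0}^{k-1}\operatorname{tr}\big(XY^iU'(X)Y^{k-1-i}\big).$$
Here $U'(X)$ is a polynomial in $X$ of degree less than $N$ with bounded coefficients. Suppose $\varrho\to\infty$. Integrality, applied to $(X,Y/\varrho,1/\varrho)$, gives $\operatorname{tr}(Y/\varrho)^{k+1}\to0$ for all $k\geq0$. This is impossible, since $Y/\varrho$ has spectral radius one.

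A subsequence therefore converges to a fixed point. By local uniqueness, it eventually lies on the corresponding branch. ∎

## 5. The ODE side

**Proposition 8.** *There is a series $G$, depending only on $\alpha$, with the following property. For each simple branch $\lambda$ there is a $G$-solution $\Phi$ of type $\lambda$ such that $\Phi(s\hbar)=\hbar^sW_s/(s+1)$ for all odd $s\ge1$.*

### A formal trace

Let
$$\mathcal M=t^{-1/2}e^{ty^2/4}\;\mathbb C[(ty^2)^{\pm1}]((y^{-1}))[[\eta]].$$
Define $\int:\mathcal M\to\mathbb C((t))[[\eta]]$ termwise, linearly in $t^{\pm1}$ and $\eta$. Odd powers of $y$ give zero, and
$$\int t^{-1/2}e^{ty^2/4}y^{2l}=\gamma_l\,t^{-l-1},\qquad\gamma_0=1,\quad\gamma_{l+1}=-2(2l+1)\gamma_l\quad(l\in\mathbb Z).$$
This formal Gaussian integral kills $y$-derivatives and commutes with $\partial_t$ and $\eta\partial_\eta$. For $u\in y^2/4+\mathbb C[[y^{-1}]]$, define the formal heat trace
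$$\Theta[u]=\int t^{-1/2}e^{tu}\sum_nt^nC_n[u].$$

**Lemma 9.** $\ \Theta[y^2/4-2(\log P_\lambda)'']=q_\lambda(t)$.

*Proof.* For $u=y^2/4$, Mehler's formula gives the integrand $(\sinh t)^{-1/2}\exp(\frac12y^2\tanh\frac t2)$. Hence $\Theta[y^2/4]=q_\emptyset$.

Let $\varphi\in y/2+y^{-1}\mathbb C[[y^{-1}]]$. The invariance of the modified KdV hierarchy under $\varphi\mapsto-\varphi$ is the classical identity
$$(2\varphi-\partial)R_n[\varphi^2+\varphi']=(2\varphi+\partial)R_n[\varphi^2-\varphi'].$$
With (1), it shows that $\Theta[\varphi^2+\varphi']-\Theta[\varphi^2-\varphi']$ has zero variation in $\varphi$. At $\varphi=y/2$ the difference is $1$.

Thus a Darboux transformation at energy $E$, with seed $e^{-y^2/4}$ times a rational function, adds $e^{tE}$ to $\Theta$. In other words, it fills one site of the Maya diagram.

By Crum's formula, the transformations at the energies $\lambda_i+r-i+\frac12$ produce the potential $y^2/4+r-2(\log P_\lambda)''$. The required trace is therefore
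$$e^{-rt}\Big(q_\emptyset+\sum_{i\le r}e^{t(\lambda_i+r-i+1/2)}\Big)=q_\lambda.\qquad∎$$

Now let $u$ be the potential (11) of a simple branch, and put $m=\frac12+\frac t{\kappa\hbar}$. Define
$$\hat R_m=(\kappa\hbar)^mR_m\Big[u+\frac1{\kappa\hbar}\Big]=\sum_n(\kappa\hbar)^nm^{\underline n}\,C_n[u]\,(1+\kappa\hbar u)^{m-n},$$
with derivatives taken in $y$. Let $b=t^{-1/2}(1+O(\hbar/t))$ be the Stirling series of $(\kappa\hbar)^{-1/2}\Gamma(m+\frac12)/\Gamma(m+1)$. Put
$$K=b\hat R_m,\qquad F=\int K .$$

To see that $K\in\mathcal M$, note that $u\in y^2\mathbb C[[\eta y,y^{-1}]]$. The terms of $\hat R_m$ with $2k$ derivatives therefore lie in $y^{-4k}e^{ty^2/4}\mathbb C[ty^2][[\eta y,y^{-1}]]$, and their sum converges. By Lemma 9,
$$F\equiv q_\lambda\pmod\eta.\tag{13}$$

### The equation for $F$

At a pole, in the local coordinate $z=y-y_i$, we have $u=2z^{-2}+u_0+u_2z^2+\cdots$. Call a function $g$ *tangent* at this pole if
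$$g=g_{-3}z^{-3}+g_0+g_1z+\cdots,\qquad g_1=-\tfrac12u_2g_{-3}.$$
This is the linearization of the trivial monodromy condition, with $g=\delta u$ and $g_{-3}=4\delta y_i$.

Let $\mathcal B$ now be formed with $u$. If $f'$ is tangent, then so is $\mathcal Bf$. Indeed, write $f=f_{-2}z^{-2}+f_0+f_1z+\cdots$, so that $2f_2=u_2f_{-2}$. Then
$$\mathcal Bf=(f_0+u_0f_{-2})(-2z^{-3}+u_2z)+\text{const}+O(z^2).$$
By induction using (1), it follows that
$$R_m\text{ has zero residue at every pole } y_i,\text{ for all } m\in\mathbb N.\tag{14}$$

Let $\mathcal T$ be the space of functions $g_++\sum c_i(y-y_i)^{-3}$ that are tangent at every $y_i$, where $g_+\in\mathbb C[y][[\eta]]$ and the $c_i$ are Puiseux series in $\eta$. Differentiating (12) shows that $\mathcal Eu\in\mathcal T$, where $\mathcal E$ acts at fixed $y$.

*Each $g_+$ extends uniquely to an element of $\mathcal T$, and this element lies in $\mathbb C((y^{-1}))[[\eta]]$.* To see this, regard $U$ as a fixed element of $\mathbb C[y][[\eta]]$. The branch is then a critical point of $\operatorname{tr}(Y^2-U(X))$ on $\mathcal C_N$, with Hessian invertible over $\mathbb C[[\eta]]$. The tangency conditions describe its first-order displacement when $\delta U=g_+$. So they have a unique solution, namely $g_+-2(\delta P/P)''$ with $P=\det(y-X)$. The coefficients of $\delta P$ lie in $\mathbb C[[\eta]]$, as required.

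Define $h_0=1$, $h_1=\mathcal B1$ and $h_{n+2}=\mathcal B\partial^{-1}h_n$. These lie in $\mathcal T$, and modulo $\eta$ the polynomial part of $h_n$ has degree exactly $n$. They are therefore a topological basis of $\mathcal T$ over $\mathbb C[[\eta]]$.

The operator $S=e^{\kappa\hbar\partial_t}$ replaces $m$ by $m+1$. Put $\mathsf D=(S-1)/(\kappa\hbar)$. The two identities (1) become
$$\mathcal BK=\mathsf DK',\qquad \mathcal EF=t\,S^{-1}\Big(\mathsf DF+\int(\mathcal Eu)K\Big).$$
For the second we use $\mathcal Em=0$ and $\kappa\hbar\,m\,b=t\,S^{-1}b$.

Since $\mathcal B$ is skew, the first identity gives $\int(\mathcal Bf)K=\mathsf D\int f'K$. Hence $\int h_{2n}K=\mathsf D^nF$ and $\int h_{2n+1}K=0$. Expanding $\mathcal Eu$ in the basis $h_n$ gives
$$\mathcal EF\in t\,\mathbb C[\partial_t][[\eta]]\,F.\tag{15}$$

### Reduction to the WKB coefficients

Expand $\hat R_m$ in $\hbar$ at fixed $\xi$ and $m$. By (2) and (11), each coefficient of $\hat R_m/V_0^m$ is a finite sum of terms $m^{\underline n}Q(\zeta)$. Here $Q$ is rational and independent of $m$. Its only poles on the Riemann sphere are at $1$ and at $-\alpha$, the latter of order at most $n$.

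For rational $g(\zeta)$,
$$\partial_\xi(g\,\xi V_0^m)=\Big[M\zeta g'+\Big(1-2m+\frac{Mm\zeta}{\zeta+\alpha}\Big)g\Big]V_0^m .$$
Modulo such derivatives, the choice $g=(\zeta+\alpha)^{-i}$ gives
$$M\alpha(m-i)(\zeta+\alpha)^{-i-1}V_0^m\equiv\big(1-2m+M(m-i)\big)(\zeta+\alpha)^{-i}V_0^m .$$
Because of the factor $m^{\underline n}$, this removes the poles at $-\alpha$ without creating denominators in $m$.

The choice $g=(\zeta+\alpha)(\zeta-1)^{-i}$, with $i\geq1$, gives a polynomial in $(\zeta-1)^{-1}$ of degree $i+1$ whose leading coefficient does not depend on $m$. This reduces the pole at $1$ to a simple pole. Its coefficient is polynomial in $m$ and vanishes on $\mathbb N$ by (14), so it is zero. We obtain
$$\hat R_m=w\,V_0^m+\partial_\xi(g\,\xi V_0^m),\qquad w\in\mathbb C[m][[\hbar]],\quad g\in\mathbb C\big[m,\tfrac1{\zeta-1},\tfrac1{\zeta+\alpha}\big][[\hbar]].\tag{16}$$

We apply three functionals that kill the last term.

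*Residue at infinity.* For $t=s\hbar$ with $s\geq-1$ odd, $\xi V_0^m$ is a Laurent series in $\zeta^{-1}$. Taking the coefficient of $\xi^{-1}$ gives
$$w|_{t=s\hbar}=\hbar^{s+1}W_s .$$
In particular, $w|_{t=-\hbar}=1$.

*Residue at zero.* For $t=0$ we have $m=\frac12$, and $\xi V_0^m$ is a power series in $\zeta$. Only the term $L/x^2$ of the potential contributes to the residue. With $\ell^2=L+\frac14$, the recursion (1) gives
$$R_m[L/x^2]=x^{-2m}\,\frac{\Gamma(\ell+m+\frac12)}{\Gamma(\ell-m+\frac12)}$$
for $m\in\mathbb N$. By polynomiality in $m$, this holds for all $m$ as an expansion in $1/\ell$. At $m=\frac12$ it equals $\sqrt{Mp^2}/x$, which is also the contribution of the leading potential $x^{2\alpha}+Mp^2/x^2$. Hence $w|_{t=0}=1$.

*Gaussian integral.* Grade by $\deg\hbar=\deg t=1$ and $\deg y=-\frac12$, so that $\xi$ and $m$ have degree zero. The $\hbar$-expansion in (16) is then the decomposition into homogeneous parts. Multiplying by $b$ and applying $\int$ degree by degree gives
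$$F=w\int bV_0^m=\frac{w\,G_0(\hbar/t)}t,\qquad G_0(0)=1,$$
where $G_0$ depends only on $\alpha$.

*Proof of Proposition 8.* Since $F$ contains no negative powers of $\eta$, the last formula shows that $w\in\mathbb C[[t,\hbar]]$. By the two residue computations, $w-1$ is divisible by $t(t+\hbar)$. Put
$$\Phi=\frac w{t+\hbar},\qquad G=\Big(1+\frac\hbar t\Big)G_0 .$$
Then $F=G\Phi$ is even in $\eta$. The even part of (15) is (5), and (13) gives the type. ∎

## 6. Proof of (a) and (b)

We first compare the vacuum values. Here $\langle j'^2\rangle_0=-\frac1{120}$, so (4) gives
$$I_1^\emptyset=p^2-\tfrac1{12},\qquad I_3^\emptyset=p^4-\tfrac12p^2+\tfrac{2c+25}{720}.$$
On the ODE side, modulo total derivatives and terms with at least six derivatives,
$$R_m\equiv V^m-\frac{m^{\underline2}}{12}V^{m-2}V''+\frac{m^{\underline4}}{120}V^{m-4}V''^2-\frac{m^{\underline6}}{864}V^{m-6}V'^4 .$$
For $N=0$ this gives
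$$MW_1=L-\tfrac{M-3}{12},\qquad M^2W_3=L^2-\tfrac{M-1}2L-\tfrac{(M-3)(M-5)(2M-1)}{240}.$$
Since $c=13-3M-12/M$, we get $W_1=I_1^\emptyset$ and $W_3=I_3^\emptyset$.

By Lemma 2(2), the series $G$ of Propositions 3 and 8 coincide. By Lemma 2(1) and (7),
$$W_s=I_s^\lambda\quad\text{on every simple branch }\lambda,\text{ for all odd } s\ge1.\tag{17}$$

Fix $\alpha>0$, and let $Z_\alpha$ be the variety of solutions $(p,z_1,\dots,z_N)$. It is defined by $N$ equations in an open subset of $\mathbb C^{N+1}$, and has finite fibres over the $p$-line by Proposition 7. So every component is a curve dominating that line, and the projection is open.

No fibre is therefore larger than the generic fibre. By Proposition 7, the generic fibre contains at most $\operatorname{par}(N)$ potentials. This proves (a).

For any finitely supported sequence $(k_s)$, the function $\det\sum k_s(I_s-W_s)$, taken on level $N$, is regular on $Z_\alpha$. By (17), it vanishes for large $|p|$, and hence everywhere.

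At a given solution, this determinant is a product of linear forms in $(k_s)$, one for each joint eigenvalue counted with multiplicity. One of these forms must vanish identically. So $(W_s)$ is a joint eigenvalue, which proves (b). ∎

## 7. Irreducibility and proof of (c)

Hermite Wronskians can have multiple zeros, so we do not yet know that all branches are simple. We use the quantum side to get around this.

Choose a finite combination $J=\sum k_sI_s$ whose level $N$ eigenvalues at $\alpha=1$,
$$\sum_s k_s(s+1)\,q_s(p,\lambda),$$
are distinct polynomials in $p$. This is possible because $\partial_pq_s=sq_{s-1}$, so the odd $q_s$ determine $\lambda$. Let $\chi$ be the characteristic polynomial of $J$ on level $N$.

**Lemma 10.** *The polynomial $\chi$ is irreducible over $\mathbb C(\alpha,p)$.*

*Proof.* A monic factor $\chi_1$ has coefficients regular for $\alpha\ne-1$. At $\alpha=1$ it selects a set $\Sigma$ of partitions of $N$. We show that for each $\lambda\ne(N)$ there is a $\mu$ with $\mu_1>\lambda_1$ and
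$$\lambda\in\Sigma\iff\mu\in\Sigma .$$
It follows that $\Sigma$ is empty or contains every partition.

*A degenerate eigenspace.* Such eigenspaces at $c=-2$ are described in general in [13]. Take $p_0=1-(\lambda_1+\lambda_2)/2$, so that the two highest particles of $\lambda$ lie at $\pm n_0$.

The odd $q_s$ record exactly the differences of occupation of the sites $n$ and $-n$. In $\lambda$, the pair $\pm n_0$ is the only doubly occupied pair. The joint eigenspace $\mathcal H$ of $\lambda$ at $(\alpha,p)=(1,p_0)$ therefore has a basis $|n\rangle$, $n>0$, obtained by removing this pair and inserting it at any vacant pair $\pm n$.

Since $\lambda_2>0$, there is a vacant pair with $n>n_0$. It gives a partition $\mu$ with $\mu_1>\lambda_1$.

*First-order splitting.* Near $(1,p_0)$, the space $\mathcal H$ extends to a holomorphic subbundle invariant under all $I_s$. The weight four part of $\mathfrak g$ has basis $\rho_3$ and $\Xi={:}\psi\,\partial\psi\,\psi^*\partial\psi^*{:}$. The element $j'^2\neq0$ has zero symbol, so its $\Xi$-component is nonzero.

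On $\mathcal H$, the off-diagonal entries of $o(\Xi)$ are a nonzero constant times $nn'$. Its diagonal entries are $\pm(q_0q_2-q_1^2)$. Moreover, $q_0,q_1,q_3$ are constant on $\mathcal H$, and $q_2=2n^2+\text{const}$. By (4) and $\partial_pq_3=3q_2$, the linear part of $I_3$ on the subbundle is
$$\theta_0+\theta_1\operatorname{diag}(n^2)+\theta_2\,(nn')_{n,n'} .$$
Here the $\theta_i$ are linear forms in $(\alpha-1,p-p_0)$, and $\theta_1,\theta_2$ are independent.

With $\ell_n=x-\theta_0-\theta_1n^2$, the characteristic polynomial of this matrix is
$$\prod_n\ell_n-\theta_2\sum_nn^2\prod_{n'\ne n}\ell_{n'} .$$
In the variables $x-\theta_0,\theta_1,\theta_2$, it is linear in $\theta_2$ with coprime coefficients. So it is irreducible.

It is also the lowest homogeneous part of the characteristic polynomial of $I_3$ on the subbundle, centred at the unperturbed eigenvalue. That polynomial is therefore irreducible over the field of meromorphic germs.

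Over this field, the kernel of $\chi_1(J)$ on the subbundle is $I_3$-invariant, so it is zero or everything. Hence either $\chi_1(J)$ or $(\chi/\chi_1)(J)$ vanishes on the subbundle. Restricting to $\alpha=1$ shows that $\Sigma$ contains both of $\lambda,\mu$ or neither. ∎

*Proof of (c).* Let $\alpha$ vary in $\mathbb C$, and consider the variety of solutions $(\alpha,p,\{z_i\})$ of the BLZ system. The simple branch $(N)$ gives an open piece of it. This piece is a graph over a connected open subset of the $(\alpha,p)$-plane meeting $\alpha>0$. Let $Z$ be the irreducible surface containing it.

By (b) and analytic continuation, $\sum k_sW_s$ is a root of $\chi$ on $Z$. We obtain a rational map from $Z$ to the surface $\chi=0$, compatible with the projections to the plane. By Lemma 10 the target is irreducible, so the map is dominant.

Outside a proper algebraic subset of the plane, $\chi$ therefore has $\operatorname{par}(N)$ distinct roots, and each is attained by a monster potential. By (a) there are no other monster potentials. ∎
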